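\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\mg}{\mathfrak}
\newcommand{\Fb}{\overline{\mathbb{F}}_{\ell}}
\newcommand{\Zb}{\overline{\mathbb{Z}}_{\ell}}
\newcommand{\Qb}{\overline{\mathbb{Q}}_{\ell}}
\newcommand{\br}{\bar{\rho}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pg}{\pi_1^{\mathrm{geo}}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
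\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Potential motivic lifts of $G$-valued Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a split connected reductive group and $\ell$ an odd prime. After enlarging the centre of $G$ if necessary, we show that every representation $\gal(\ov F/F)\to G(\Fb)$ of a number field $F$, whatever its image, becomes over a linearly disjoint finite extension the reduction of a motivic representation whose algebraic monodromy group contains $G^{\mr{der}}$. The extension is totally real if $F$ is totally real and the representation is odd. The lift is Hodge--Tate regular if $G$ has no factor of type $E_8$.
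\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a split connected reductive group over $\Z$, let $\ell$ be an odd prime, let $F$ be a number field with absolute Galois group $\Gamma_F$, and let $\br\colon\Gamma_F\to G(\Fb)$ be continuous. Generalizations of Serre's conjecture predict, under a parity condition at infinity, that $\br$ is the reduction of the $\ell$-adic realization of a motive. Galois deformation theory gives evidence for every $G$. For $\br$ odd and irreducible, $\ell$ large, and under local hypotheses, Fakhruddin, Khare and Patrikis construct lifts that are geometric in the sense of Fontaine--Mazur (\cite{fkp1}; see also \cite{np}). Their method does not place these lifts in the cohomology of any variety. Lifts coming from algebraic geometry have been obtained, after a finite extension of $F$, by Taylor for $\mr{GL}_2$ (\cite{taylor}), and by means of the Dwork family for $\mr{GSp}_{2n}$ and $\mr{GL}_n$ (\cite{hsbt}, \cite{blggt}, \cite{qian}). Automorphy lifting theorems reach some other groups through a representation $G\to\mr{GL}_N$ (\cite{bce}, \cite{pt}). This requires hypotheses both on $G$ and on the image of $\br$, and the note \cite{fkp2} shows that the latter fail for many natural examples, even when $G$ is classical.

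In this paper we prove the potential form of the prediction for every $G$, with no hypothesis on the image or on the ramification of $\br$.

\begin{defn}\label{def}
A continuous $\Qb$-representation of $\Gamma_F$ is \emph{motivic} if each of its irreducible constituents is a subquotient of some $H^i(X_{\ov F},\Qb)(j)$, with $X$ smooth and projective over $F$. A $G$-valued representation is motivic if its composite with every algebraic representation of $G$ is. For $F$ totally real, $\br$ is \emph{odd} if the fixed space of each complex conjugation on $\Lie G^{\mr{der}}$ has the dimension of the flag variety of $G$.
\end{defn}

We call a cocharacter $\delta$ of $G$ \emph{principal} if $\la\alpha,\delta\ra=1$ for every simple root $\alpha$. One exists if the centre of $G$ is a torus (so for adjoint groups, $\mr{GL}_n$, $\mr{GSp}_{2n}$ and $\mr{GSpin}_{2n+1}$), and also for $\mr{SO}_N$. Any $G$ embeds in a group $(G\times\Gm)/\mu_2$ with the same derived group that has one; this is the usual passage to the $C$-group (\cite{bg}). Here is the main result (Theorem \ref{main} below).

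\begin{thm}\label{intro}
Suppose $G$ has a principal cocharacter $\delta$. Let $\br\colon\Gamma_F\to G(\Fb)$ be any continuous homomorphism, and let $F^{\mr{av}}/F$ be a finite extension. Then there are a finite Galois extension $F'/F$, linearly disjoint from $F^{\mr{av}}$, and a motivic lift
\[
\rho\colon\Gamma_{F'}\to G(\Zb)
\]
of $\br|_{\Gamma_{F'}}$ with the following properties.
\begin{enumerate}
\item The Zariski closure of the image of $\rho$ contains $G^{\mr{der}}$.
\item In each simple factor of $G^{\mr{ad}}$ not of type $E_8$, all the Hodge--Tate cocharacters of $\rho$ are conjugate to $\delta$. In particular, $\rho$ is Hodge--Tate regular if $G$ has no factor of type $E_8$.
\item If $F$ is totally real and $\br$ is odd, then $F'$ is totally real.
\end{enumerate}
\end{thm}

Taking $F^{\mr{av}}$ to contain the field cut out by $\br$, we lose none of the image of $\br$. Part (3) holds under a slightly weaker condition than oddness. That condition covers the $\mr{SO}_N$-valued representations with $N\equiv 2\pmod 4$, $N>6$, in \cite{fkp2}. These cannot be odd, and it is left open there whether they have geometric $\mr{SO}_N$-regular lifts. Potentially they do, with the repeated Hodge--Tate weight that is predicted in \emph{loc.\ cit.}

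\begin{cor}\label{so}
Let $F$ be totally real, $n\ge4$, and $\br\colon\Gamma_F\to\mr{SO}_{2n}(\Fb)$. Suppose that for each complex conjugation the dimensions of the two eigenspaces differ by at most $2$. Then over a totally real extension, linearly disjoint from any given one, $\br$ has a motivic lift with Zariski-dense image in $\mr{SO}_{2n}$ and Hodge--Tate weights $1-n,\dots,-1,0,0,1,\dots,n-1$.
\end{cor}

The proof follows Taylor's pattern. One needs a family of motives with monodromy group $G$ whose mod $\ell$ monodromy contains the image of $\br$, and one then finds a point on a twisted cover of the base. The rigid local systems for exceptional groups in \cite{dr1}, \cite{yun}, \cite{gm} and \cite{gly} have fixed local monodromy, so each yields a single finite group for a given $\ell$. (For other examples of types $G_2$ and $E_6$ see \cite{dr2} and \cite{klm}.) We need a substitute for the parameters of the hypergeometric equation. In \S\ref{pairs} and \S\ref{longroot} we construct, for every simple type and in every characteristic other than $2$, a one-parameter family of physically rigid local systems on $\PP^1\setminus\{0,1,\infty\}$. For classical groups these are hypergeometric, and for $E_8$ they deform Yun's example. For $G_2$, $F_4$, $E_6$ and $E_7$ they come from the fact that a certain Levi subgroup has a polynomial ring of invariants on the minimal nilpotent orbit. The choice of this Levi subgroup was suggested by the ``free-field fixtures'' of \cite{cdt}.

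We must also know that these local systems come from geometry. F\ae rgeman (\cite{fae}) derives this for rigid $G$-local systems from the geometric Langlands correspondence, using some results announced there as forthcoming. So as not to depend on these, we prove what we need in Appendix \ref{origin}, from L.~Lafforgue's theorem for $\mr{GL}_n$.

Let us be clear about what is not proved. We do not treat $\ell=2$ or disconnected $G$. Our $E_8$-families have no regular unipotent local monodromy, and we make no claim about their Hodge--Tate weights. Nor do we show that $\rho$ is automorphic. The authors of \cite{fkp2} ask for a group-intrinsic approach to potential automorphy; our families can play the part of the Dwork family in it, but the automorphy lifting theorems remain to be found.

\subsection*{Notation}
For a split group we write $B=TU$ for a Borel subgroup, $\Phi$ for the roots and $W$ for the Weyl group, and we use Bourbaki's numbering. A subgroup is \emph{$G$-irreducible} if it lies in no proper parabolic subgroup. The $\ell$-adic cyclotomic character is $\kappa$, and $\pg$ is the geometric fundamental group. Motivic representations are stable under subquotients, extensions, duals and tensor products. They include the compactly supported cohomology of every variety, and the property can be checked over a finite extension.

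\section{Three theorems from the literature}

\begin{thm}[Moret-Bailly \cite{mb}]\label{MB}
Let $X$ be a smooth geometrically connected variety over a number field $F$, let $S$ be a finite set of places, and let $\mc U_v\subset X(F_v)$ be open and nonempty for $v\in S$. There are a finite extension $F'/F$ in which $S$ splits completely and a point of $X(F')$ that lies in $\mc U_v$ at every place above each $v\in S$.
\end{thm}

\begin{thm}[Larsen--Pink {\cite[Theorem 0.5]{lp}}]\label{LP}
Let $G$ be a simple adjoint group over $\Fb$. There is a constructible family of proper closed subgroups of $G$ such that every finite subgroup $\Delta$ contained in none of them satisfies $(G^\varphi)^{\mr{der}}\subset\Delta\subset G^\varphi$ for some Steinberg endomorphism $\varphi$.
\end{thm}

\begin{thm}[L.~Lafforgue \cite{laf}]\label{Laf}
For the function field of a curve over $\F_q$, with $\ell\nmid q$, there is a bijection between cuspidal automorphic representations of $\mr{GL}_n$ with central character of finite order and irreducible, almost everywhere unramified $n$-dimensional $\Qb$-representations of the Galois group with determinant of finite order. It is compatible with the local Langlands correspondence at every place, and these Galois representations are pure of weight $0$.
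\end{thm}

\section{Rigid pairs}\label{pairs}

Let $k_0$ be $\Fb$ or $\Qb$, and let $\Omega$ be an algebraically closed extension of $k_0$ of infinite transcendence degree. We call $\tau\in\Omega$ \emph{generic} if $\tau\notin k_0$. To each simple type we attach a group $H$ and two subsets $\mc C,\mc D\subset H$:
\begin{center}\small
\begin{tabular}{|c|c|c|c|}\hline
type & $H$ & $\mc C$ & $\mc D$\\ \hline
$A_{n-1}$, $n\ge3$ & $\mr{SL}_n$ & transvections & unipotent elements\\
$B_n$, $n\ge3$ & $\mr{SO}_{2n+1}$ & $-$reflections & unipotent elements\\
$C_n$, $n\ge1$ & $\mr{Sp}_{2n}$ & transvections & unipotent elements\\
$D_n$, $n\ge4$ & $\mr O_{2n}$ & reflections & char.\ poly.\ $(X-1)^{2n-1}(X+1)$\\
$G_2,F_4,E_6,E_7$ & simply connected & long root elements & $z\cdot$(unipotent elements)\\
$E_8$ & $E_8$ & the class $4A_1$ & conjugates of lifts of $-1\in W$\\ \hline
\end{tabular}
\end{center}
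Here $z$ is the nontrivial central element in type $E_7$, and $z=1$ otherwise. Given a cocharacter $\lambda$ of $H$, a \emph{$\tau$-pair} is a pair $(a,b)\in H^2$ with $a$ conjugate to $\lambda(\tau)$, $b\in\mc C$ and $ab\in\mc D$.

\begin{prop}\label{rigid}
For each type there is a dominant cocharacter $\lambda\neq0$, fixed by no nontrivial diagram automorphism and regular in type $E_8$, such that the following hold for both choices of $k_0$.
\begin{enumerate}
\item For generic $\tau$, the $\tau$-pairs form exactly one $H(\Omega)$-conjugacy class, and each generates a Zariski-dense subgroup of $H$. Except in type $E_8$, $(ab)^2$ is a regular unipotent element of $H^0$.
\item For all but finitely many $\bar\tau\in\Fb^\times$, some $\bar\tau$-pair lifts to a $\tau$-pair in $H(\Zb)$, where $\tau$ is the Teichm\"uller lift of $\bar\tau$.
\end{enumerate}
\end{prop}

We prove this here for the classical types and $E_8$, and in \S\ref{longroot} for the others.

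\subsection{The classical groups}
Let $V$ be the standard representation. Choose $\lambda$ regular and dominant, vanishing on no nonzero weight of $V$, and such that
\begin{equation}\label{ratio}
\la\beta,\lambda\ra/\la\alpha,\lambda\ra\notin\Z\qquad\text{for all roots }\beta\ne\pm\alpha .
\end{equation}
These conditions define a nonempty open cone. They imply that the weights of $\lambda$ on $V$ are distinct, and that no nontrivial diagram automorphism fixes $\lambda$.

Put $\epsilon=-1$ in type $B$ and $\epsilon=1$ otherwise. For a $\tau$-pair, $\epsilon a$ and $ab$ have prescribed coprime characteristic polynomials, and their quotient $\epsilon b$ is a pseudo-reflection. By Levelt's theorem (\cite[\S3]{bh}; the proof works over any field), two such matrices act irreducibly and are simultaneously conjugate in $\mr{GL}(V)$ to the two companion matrices. In types $B,C,D$ the contragredients of the companion matrices satisfy the same conditions, so the companion matrices preserve a nondegenerate form, unique up to a scalar. The form is alternating if the pseudo-reflection has determinant $1$, and symmetric otherwise. Thus $\tau$-pairs exist, and they are unique up to $H$-conjugacy, because a conjugating matrix can be rescaled to lie in $H$. A companion matrix has one Jordan block for each eigenvalue, so $(ab)^2$ is regular. When the two polynomials are coprime modulo $\ell$, the construction works over $\Zb$, since a primitive invariant form is then perfect. This proves (2).

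Let $\Gamma$ be the Zariski closure of $\la a,b\ra$, with $a=\lambda(\tau)$. Since $\lambda(\Gm)\subset\Gamma^0$, the space $V$ is a sum of pairwise non-isomorphic irreducible $\Gamma^0$-modules, which $\epsilon b$ permutes transitively. A pseudo-reflection can permute several summands transitively only if they are two lines, and then it has trace $0$. This is impossible, since $\dim V=2$ only when $b$ is a transvection. So $\Gamma^0$ is irreducible, hence reductive, with maximal torus $\Gamma^0\cap T$.

A root subgroup of $\Gamma^0$ of $\lambda$-weight $w>0$ lies in $U$, and its coordinate in $U_\beta$ is zero or a monomial of degree $\la\beta,\lambda\ra/w$. One of these degrees is $1$, so by \eqref{ratio} the subgroup is some $U_\alpha$. The same holds for $w<0$. Hence $T$ normalizes $\Gamma^0$. By Borel--de Siebenthal, a proper connected reductive subgroup of maximal rank in a classical group of characteristic $\ne2$ is reducible on $V$. Thus $\Gamma^0T=H^0$, and $\Gamma=H$.

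\subsection{The group $E_8$}
The class $\mc C$ contains $x_{\alpha_2}(1)x_{\alpha_3}(1)x_{\alpha_5}(1)x_{\alpha_7}(1)$. In every characteristic it has dimension $128=\dim B$ and meets the big cell $Bw_0B$, where $w_0=-1$ (see \cite{lus}, and \cite[\S3.2]{cos} for bad characteristic). Lifting a conjugating element from $\Fb$, we find $u\in U(\Zb)$ and a lift $n_0\in N(T)(\Zb)$ of $w_0$ such that $un_0\in\mc C$ in both characteristics. All lifts of $w_0$ are conjugate involutions, and $\dim\mc D=128$ as well.

The centralizer in $B$ of an element of $Bw_0B$ injects into $T[2]$. So each of $\mc C$ and $\mc D$ meets the big cell in a single, dense, $B$-orbit. Each therefore has only finitely many $B$-orbits (\cite{knop}), and these are defined over $k_0$.

\begin{lem}\label{normal}
Let $t\in T(\Omega)$ satisfy $\alpha(t)\notin k_0$ for all roots $\alpha$. If $a\in tU$, $b\in\mc C$ and $ab\in\mc D$, then $(a,b)$ is $B$-conjugate to $(tu^{-1},un_0)$.
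\end{lem}
\begin{proof}
The elements $b$ and $ab$ lie in the same cell $UT\dot wU$, and $w^2=1$ because $ab$ is an involution. Let $\pi$ be the projection of this cell to $T$, so that $\pi(ab)=t\pi(b)$. If $w\neq-1$, then $-w$ is a nonempty product of reflections in orthogonal roots, so $w$ fixes a root $\alpha$. Then $\alpha\circ\pi$ is invariant under $B$-conjugation, so its values on $\mc C$ and $\mc D$ lie in $k_0$. This contradicts $\alpha(t)\notin k_0$. Hence $w=-1$, and we may assume $b=un_0$. The relation $(aun_0)^2=1$ puts $au$ in $B\cap n_0Bn_0^{-1}=T$, so $au=t$.
\end{proof}

The pair $(tu^{-1},un_0)$ has product $tn_0\in\mc D$. For regular $\lambda$, taking $t=\lambda(\tau)$ therefore gives existence, uniqueness and (2).

For density, first take $t$ with coordinates algebraically independent over $k_0$. The closure $\Gamma_t$ of $\la tu^{-1},un_0\ra$ contains the maximal torus $T_t\subset B$ through $tu^{-1}$. Identify $T_t$ with $B/U$, and let $\Psi(t)\subset\Phi$ be the set of its nonzero weights on $\Lie\Gamma_t$. For $w\in W$ we have $\Psi(wt)=\Psi(t)$, since $wt$ and $t$ are conjugate under $\mr{Aut}(\Omega/k_0)$. Applying Lemma \ref{normal} to the other Borel subgroups containing $T_t$ gives $\Psi(wt)=w\Psi(t)$. So $\Psi(t)$ is empty or all of $\Phi$. The group $\Gamma_t/\Gamma_t^0$ is generated by the involution $tn_0$, so $\Gamma_t^0$ contains the nontrivial unipotent element $(un_0)^2$ and is not a torus. Hence $\Gamma_t=H$.

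The set of $t$ for which $\la tu^{-1},un_0\ra$ acts irreducibly on $\Lie H$ is thus a dense open subset of $T$, in both characteristics. Choose a regular dominant $\lambda$ whose image meets both open sets. A generic $\tau$-pair then generates an infinite group acting irreducibly on $\Lie H$, and such a group is dense.

\section{The groups $G_2$, $F_4$, $E_6$ and $E_7$}\label{longroot}

In this section $G=H$ is one of these simply connected groups. Its rank is $r$ and its dual Coxeter number is $h$, so $\dim\mc C=2h-2$. We choose $\lambda$ as follows, and let $L$ be its centralizer.
\begin{center}
\begin{tabular}{|c|c|c|c|c|}\hline
$G$ & $\lambda$ & type of $L$ & $|\Phi_L^+|$ & $h$\\ \hline
$G_2$ & $\omega_1^\vee$ & $A_1$ (long) & 1 & 4\\
$F_4$ & $\omega_3^\vee$ & $A_2\wt A_1$ & 4 & 9\\
$E_6$ & $3\omega_3^\vee+6\omega_5^\vee$ & $A_2A_1A_1$ & 5 & 12\\
$E_7$ & $\omega_4^\vee$ & $A_3A_2A_1$ & 10 & 18\\ \hline
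\end{tabular}
\end{center}
In each case
\begin{equation}\label{dim}
r+|\Phi_L^+|=h-1,\qquad\text{that is,}\qquad\dim L+r=\dim\mc C .
\end{equation}
Let $\tau$ be generic and $a=\lambda(\tau)$. For $x\in\mc C$ we write $U_x$ for the root subgroup containing $x$, $e_x\in\mg g$ for the corresponding root vector, and $\Gamma_x$ for the Zariski closure of $\la a,x\ra$.

\subsection{The action of $L$ on $\mc C$}

\begin{lem}\label{count}
Let $M\supset T$ be a proper Levi subgroup, and $M'$ a simple factor of $M$ containing a long root of $G$. Let $h'$ be the dual Coxeter number of $M'$, and $n$ the number of positive roots of $L\cap M$. Then $h'\le r+n$. Equality is possible only if $(G,M')$ has type $(G_2,A_1)$, $(F_4,B_3)$, $(E_6,D_5)$ or $(E_7,E_6)$. If $M'$ has type $A_5$, then one of its roots vanishes on $\lambda$.
\end{lem}
\begin{proof}
For $G_2$ this is clear. Otherwise $L$ is the centralizer of a cocharacter $\lambda_0$ with $|\la\alpha,\lambda_0\ra|\le4$ for all roots: take $\omega_3^\vee+\omega_5^\vee$ in type $E_6$, and $\lambda$ in the other types. Choose a base of $M'$ for which $\lambda_0$ is dominant. The coefficients, in the highest root of $M'$, of the simple roots not vanishing on $\lambda_0$ then have sum at most $4$. The Dynkin diagrams now give these lower bounds for the number of positive roots of $M'$ vanishing on $\lambda_0$:
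\[
\begin{array}{c|cccccccc}
M'&A_5&A_6&B_3&C_3&D_4&D_5&D_6&E_6\\ \hline
h'&6&7&5&4&6&8&10&12\\
\text{bound}&1&2&1&1&1&2&4&5
\end{array}
\]
Every $M'$ not in the table has $h'<r$.
\end{proof}

\begin{lem}\label{generic}
\begin{enumerate}
\item For $x$ in a dense open subset of $\mc C$, the group $\Gamma_x$ is $G$-irreducible.
\item In characteristic $0$, the points of $\mc C$ with infinite stabilizer in $L$ form a subset of codimension at least $2$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\nu\ne0$ be a cocharacter of $T$, with parabolic subgroup $P$ and centralizer $M$. By the Bruhat decomposition, $\mc C\cap P$ is the union of the $P$-orbits $\mc C_\beta$ of the $x_\beta(1)$, for $\beta$ long with $\la\beta,\nu\ra\ge0$. Taking limits along $\nu$ shows that $\mc C\cap M$ is the union of the classes of long root elements of the factors $M'$.

The dimension of $\mc C_\beta$ is one more than the number of roots $\gamma$ with $\la\gamma,\beta^\vee\ra<0$ and $\la\gamma,\nu\ra\ge0$. The roots with $\la\gamma,\beta^\vee\ra<0$ are $-\beta$ and $h-2$ pairs with sum $-\beta$. So $\dim\mc C_\beta\le h-1$ if $\la\beta,\nu\ra>0$, while $\dim\mc C_\beta=h+h'-2$ if $\beta$ is a root of $M'$. The group $L\cap P$ has codimension $|\Phi_L^+|-n$ in $L$. By \eqref{dim} we get $\dim L\cdot\mc C_\beta\le\dim\mc C-2$ in the first case, and in the second
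\begin{equation}\label{cell}
\dim L\cdot\mc C_\beta\le\dim\mc C-1-(r+n-h').
\end{equation}
A parabolic subgroup containing $\lambda(\Gm)$ is $L$-conjugate to one containing $T$, so (1) follows from Lemma \ref{count}.

An infinite stabilizer contains a torus or a unipotent subgroup of dimension one. In the first case $x$ lies in some $L\cdot(\mc C\cap M')$, which has dimension at most
\[
2(|\Phi_L^+|-n)+2h'-2\le\dim\mc C-2 .
\]
In the second case $e_x$ commutes with a nonzero nilpotent $\xi\in\Lie L$. There are finitely many $L$-orbits of such $\xi$. Fix one $\xi$, with a Jacobson--Morozov cocharacter $\nu$ in $T\cap L^{\mr{der}}$. The centralizer of $\xi$ lies in $\Lie P$, so by \eqref{cell} we need only consider those $\mc C_\beta$ for which equality holds in Lemma \ref{count}.
\begin{itemize}
\item In $G_2$ we have $\nu=\pm\alpha_2^\vee$, so $M$ has no long roots.
\item In $F_4$, $M'=B_3$ would make $\nu$ proportional to a short root. This root would belong to $L$, giving $n=3$, and equality fails.
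\item In $E_6$, $M'=D_5$ would make $\nu$ a multiple of a minuscule coweight. This is impossible, since $\nu$ is conjugate to $-\nu$.
\item In $E_7$, $M'=E_6$ forces $n=5$, and $\nu$ is conjugate to $2\omega_7^\vee$. The centralizer of $\xi$ in $\Lie M$ is then $\mg f_4$, in which the long root vectors of $G$ form a set of dimension $16$. The projection $\mc C_\beta\to\mc C\cap M'$ has fibres of dimension $28-22=6$, and it preserves the property of commuting with $\xi$. Finally $\dim L\cdot\xi\le2(10-n)=10$. So this case contributes a set of dimension at most $16+6+10=\dim\mc C-2$.\qedhere
\end{itemize}
\end{proof}

\begin{lem}\label{smooth}
If $\Gamma_x$ is $G$-irreducible, then it is connected and semisimple, and it fixes no nonzero vector of $\mg g^*$. Consequently the map $\mu\colon G^2\to G$, $(g,g')\mapsto gag^{-1}g'xg'^{-1}$, is smooth at $(1,1)$.
\end{lem}
\begin{proof}
Normalize the invariant form on $\mg g$ by $(e_\alpha,e_{-\alpha})=1$ for long roots. For $y\in\mc C$,
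\[
\Ad(y)v=\bigl(1+\ad e_y+\tfrac12(\ad e_y)^2\bigr)v=v+[e_y,v]-(e_y,v)e_y .
\]
Any two long root vectors can be conjugated simultaneously into root spaces. So either they are orthogonal, with bracket zero or a long root vector, or they are opposite root vectors of a long root $\mr{SL}_2$.

The conjugacy class $\mc X$ of $x$ in $\Gamma_x=\Gamma_x^0\la x\ra$ is an irreducible variety. Suppose $(e_x,e_y)=0$ for all $y\in\mc X$. The span of the $e_y$ is then isotropic, and it is a subalgebra by the formula above. The long root vectors in it, together with $0$, are closed under the bracket and act nilpotently on $\mg g$. By Jacobson's form of Engel's theorem (\cite[II.2]{jac}) they are simultaneously strictly triangular. So $\mc X$ generates a nontrivial normal unipotent subgroup of $\Ad\Gamma_x$, which by Borel--Tits contradicts irreducibility.

Hence the function $y\mapsto(e_x,e_y)$, which vanishes at $x$, is not constant. For some $y\in\mc X$, then, $x$ and $y$ are opposite unipotent elements of a long root $\mr{SL}_2$, and $xy$ is semisimple of infinite order. As the characteristic is not $2$, they generate a dense subgroup of this $\mr{SL}_2$. So $U_x\subset\Gamma_x$ and $\Gamma_x$ is connected. Being $G$-irreducible, it is semisimple, and so it is generated by the conjugates of $U_x$.

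Suppose $\Gamma_x$ fixes $0\ne v\in\mg g^*$. The orbit of $v$ is closed, since otherwise its stabilizer would lie in a proper parabolic subgroup (\cite{kempf}). Every orbit in $\mg g^*$ contains a form vanishing on $\Lie U$ (\cite[\S3]{kw}), so after conjugation we may assume $v\in\mg t^*$. The connected stabilizer $C$ of $v$ contains $T$ and $\Gamma_x$. It is therefore semisimple of rank $r$, and its roots lie in $\Psi=\{\alpha:v(d\alpha^\vee)=0\}$. Since $G$ is simply connected and $v\neq0$, the characteristic must be $\ell$, and the closed subsystem $\Psi^\vee$ spans a sublattice of $\Z\Phi^\vee$ of finite index divisible by $\ell$. By Borel--de Siebenthal, $\ell=3$ and $\Psi$ has type $\wt A_2$, $A_2\wt A_2$, $3A_2$ or $A_5A_2$. So $C$ either has no long roots or is not simple.

But $U_x$ is a long root subgroup for any maximal torus of $C$ containing the diagonal torus of the $\mr{SL}_2$ above. So $C$ is not simple and $\Gamma_x$ lies in one of its factors. Then $\Gamma_x$ centralizes a nontrivial torus, a contradiction.

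Finally, up to translation the image of $d\mu$ is $(1-\Ad a^{-1})\mg g+(1-\Ad x)\mg g$, whose annihilator is $(\mg g^*)^{\Gamma_x}=0$.
\end{proof}

\subsection{The ring of invariants}
Let $\tilde\alpha$ be the highest root and $Q$ the normalizer of $U_{\tilde\alpha}$. Let $A$ be the graded ring of functions on the line bundle $G\times^QU_{\tilde\alpha}$ over $\Z$. It is flat, and its formation commutes with base change by Kempf's vanishing theorem. The geometric fibres of $\ov{\mc C}=\Spec A$ are normal and map bijectively onto $\mc C\cup\{1\}$. In characteristic $0$, $\ov{\mc C}$ is the closure of the minimal nilpotent orbit.

Let $\chi_1,\dots,\chi_r$ be the fundamental characters of $G$, and put $f_i(x)=\chi_i(ax)$. The map $f=(f_i)\colon\ov{\mc C}\to\A^r$ is $L$-invariant. It is dominant in both characteristics, by Lemmas \ref{generic}(1) and \ref{smooth}.

\begin{prop}\label{inv}
Each fibre of $f\colon\ov{\mc C}(\Omega)\to\Omega^r$ contains exactly one closed $L$-orbit.
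\end{prop}
\begin{proof}
Suppose first that the characteristic is $0$, and put $R=A_\Omega^L$. We show that $R=\Omega[f_1,\dots,f_r]$.

The Kirillov--Kostant form on $\mc C$ has degree $1$ for the grading, so its volume form has degree $h-1$. Contracting the volume form with the vector fields of a basis of $\Lie L$ gives, by \eqref{dim}, an $r$-form $\eta$ of degree $h-1$. Where stabilizers are finite, $\eta$ generates the line bundle of $r$-forms killed by contraction with $\Lie L$. By Lemma \ref{generic}(2) and normality,
\[
df_1\wedge\dots\wedge df_r=J\eta\qquad\text{with }0\ne J\in A_\Omega .
\]
Now $f_i$ has degree at most $d_i=\la\omega_i,\tilde\alpha^\vee\ra$, and $\sum d_i=h-1$. Hence $J$ is constant. Moreover the components $g_i$ of degree $d_i$ of the $f_i$ also satisfy $dg_1\wedge\dots\wedge dg_r=J\eta$. So $g=(g_i)\colon\ov{\mc C}\to\A^r$ is smooth outside codimension $2$.

The variety $\Spec R$ is normal of dimension $r$, and each of its prime divisors is dominated by a prime divisor of $\ov{\mc C}$. So the map $\Spec R\to\A^r$ induced by $g$ is \'etale in codimension $1$. A morphism of finite type from a normal scheme to a regular scheme that is \'etale in codimension $1$ is \'etale; this form of purity needs no quasi-finiteness hypothesis (\cite[Tag 0EA4]{stacks}). Our map is therefore \'etale at the vertex, so the $g_i$ generate the graded ring $R$. By induction on the degree, so do the $f_i$.

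Now work over the discrete valuation ring $\Lambda=\Z[\tau]_{(\ell)}$, with $\tau$ an indeterminate. We have shown that $A_\Lambda^L[1/\ell]=\Lambda[1/\ell][f_1,\dots,f_r]$. The $f_i$ are algebraically independent modulo $\ell$, so $A_\Lambda^L=\Lambda[f_1,\dots,f_r]$. By Seshadri's theorem (\cite{ses}), the $\Omega$-points of $\Spec A_\Lambda^L$ correspond to the closed $L$-orbits in $\ov{\mc C}(\Omega)$, in either characteristic.
\end{proof}

\begin{lem}\label{irred}
If $x\in\mc C\cup\{1\}$ and $ax\in\mc D$, then $x\ne1$ and $\Gamma_x$ is $G$-irreducible.
\end{lem}
\begin{proof}
Clearly $x\ne1$. If $\Gamma_x$ is reducible, we conjugate by $L$ and project to a Levi factor. We may then assume that $x$ lies in a simple factor $M'$ of a proper Levi subgroup $M\supset T$. The images of $a$ and $z$ in $M/M'$ coincide. As $\tau$ has infinite order, $\lambda(\Gm)\subset M'$ and $z\in M'$. In $G_2$ this is absurd, because $\lambda$ is the coroot of a short root.

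In the other types we find a classical group containing $a$, $x$ and $z$, on whose standard representation $\lambda$ has a nonzero weight of multiplicity greater than the rank of $x-1$. Then $ax$ has an eigenvalue of infinite order, a contradiction. Normalize lengths so that coroots of long roots have norm $2$. In types $F_4$ and $E_7$, $\lambda$ has norm $12$.
\begin{itemize}
\item In $F_4$, $M'$ lies in a subsystem subgroup $\mr{Sp}_6$ or $\mr{Spin}_7$. Up to signed permutations, $\lambda$ is then $(2,1,1)$ or $(2,2,2)$, and $x-1$ has rank $1$ or $2$, respectively.
\item In $E_7$ we have $z=\alpha_2^\vee(-1)\alpha_5^\vee(-1)\alpha_7^\vee(-1)$ for any base, so $M'$ lies in a subsystem subgroup $\mr{Spin}_{12}$. There $\lambda$ is $(3,1,1,1,0,0)$, $(2,2,2,0,0,0)$ or $(2,2,1,1,1,1)$, and $x-1$ has rank $2$.
\item In $E_6$ the coweight $\lambda/3$ is not in the coroot lattice. For any base, its coefficients at $\alpha_1^\vee,\alpha_3^\vee,\alpha_5^\vee,\alpha_6^\vee$ are therefore not integers. So $M'=\mr{SL}_6$, and no weight of $\lambda$ on the standard representation is zero. Two of these weights coincide by Lemma \ref{count}, and $x-1$ has rank $1$.\qedhere
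\end{itemize}
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{rigid}]
The set $\{x\in\ov{\mc C}:ax\in\mc D\}$ is a fibre of $f$. By Lemma \ref{irred} and the Hilbert--Mumford criterion, all its $L$-orbits are closed. By Proposition \ref{inv} it is a single orbit, so the $\tau$-pairs form exactly one class.

By Lemma \ref{smooth}, the image of $\mu^{-1}(\mc D)\to\mc D$ contains a nonempty open set. This image is a single conjugacy class, so $z^{-1}ax$ is regular unipotent. Thus $\Gamma_x$ is a connected semisimple group containing a regular unipotent element. By \cite[Theorem 1.4]{tz} it is $G$, or of type $A_1$, or $F_4\subset E_6$. The second case is excluded because $x$ is unipotent but not regular. The third is excluded because $\lambda$ is not conjugate to $-\lambda$. This proves (1).

By constructibility, for almost all $\bar\tau$ there is a $\bar\tau$-pair $(\lambda(\bar\tau),\bar x)$ at which $\mu$ is smooth. Lift $\bar x$ to a long root element over $\Zb$, and lift $\lambda(\bar\tau)\bar x$ to an element of $\mc D$. Hensel's lemma for $\mu$ gives (2).
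\end{proof}

\section{Arithmetic local systems}\label{arith}

In this section $G$ is simple and adjoint, with simply connected cover $\wt G$ and principal cocharacter $\delta$. A bar denotes reduction to $\Fb$.

\begin{prop}\label{families}
Let $d$ and $e$ be positive integers. There exist:
\begin{itemize}
\item an integer $m$ prime to $d$ and a power $q$ of $\ell^e$; we put $K=\Q(\zeta_m)$ in types $A_n$ $(n\ge2)$ and $E_6$, and $K=\Q(\zeta_m)^+$ otherwise;
\item an open subscheme $Y\subset\PP^1_K$ with a rational tangential base point, giving an inertia group $I\subset\pg(Y)$ and a section $s\colon\Gamma_K\to\pi_1(Y)$;
\item a continuous $\theta\colon\pi_1(Y)\to G(\Zb)$ and a lift $\tilde\theta\colon\pg(Y)\to\wt G(\Zb)$ of $\theta|_{\pg(Y)}$,
\end{itemize}
with the following properties.
\begin{enumerate}
\item $\tilde\theta(g\gamma g^{-1})=\Ad(\theta(g))\tilde\theta(\gamma)$ for $g\in\pi_1(Y)$ and $\gamma\in\pg(Y)$.
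\item The image of $\tilde\theta$ is Zariski-dense, and its reduction contains $\wt G(\F_q)$. The image of $\bar\theta$ lies in $G(\F_q)$.
\item If $G\ne E_8$, then $\tilde\theta(I)\subset U$ and $\theta(s(\sigma))\in\delta(\kappa(\sigma))U$ for all $\sigma\in\Gamma_K$. If $G=E_8$, then $\bar\theta(s(c))$ is $G(\F_q)$-conjugate to $\delta(-1)$ for every complex conjugation $c$.
\item For every representation $V$ of $\wt G$, the local system $V\circ\tilde\theta$ is of geometric origin, in the sense of Appendix \ref{origin}.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Choice of the parameter.} Let $H$ and $\lambda$ be as in Proposition \ref{rigid}, so that $G$ is the identity component of $H^{\mr{ad}}=H/Z(H)$. Let $e_1$ be a large multiple of $2e$ and $e_2$ a large odd integer. Let $p_i$ be a primitive prime divisor of $\ell^{e_i}-1$, and put $m=p_1p_2$. Then the $p_i$ are as large as we like, the order of $\ell$ modulo $m$ is divisible by $e$, and $-1$ is not a power of $\ell$ modulo $m$. Take $\bar\tau$ of order $m$, and let $(a,b)$ be a pair over $\Zb$ as in Proposition \ref{rigid}(2).

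A constructible property of $\tau$-pairs that holds for generic $\tau$ holds for almost all $\tau\in k_0$. So we may assume that $(a,b)$ is the unique $\tau$-pair over $\Qb$ up to conjugacy, and that $(\bar a\bar b)^2$ is regular if $G\ne E_8$. We may assume that $\la a,b\ra\cap H^0$ acts irreducibly on $\Lie H$; as it contains a nontrivial unipotent element, $\la a,b\ra$ is then dense. Finally we may assume that Theorem \ref{LP} applies to the intersection $\Delta$ of $G$ with the image of $\la\bar a,\bar b\ra$ in $H^{\mr{ad}}$.

\emph{The mod $\ell$ monodromy.} After conjugation, the endomorphism $\varphi$ in Theorem \ref{LP} is $\psi\circ\Fr_q$. Here $q$ is a power of $\ell$, and $\psi$ is a diagram automorphism or the special isogeny of $G_2$ in characteristic $3$. Since $\varphi$ fixes $\bar a$, we have $q\psi\lambda\equiv w\lambda\pmod m$ in the coweight lattice, for some $w\in W$. As the $p_i$ are large, this forces $\psi\lambda=c\,w\lambda$ with $c\in\Q$. Comparing norms rules out the special isogeny and gives $c=\pm1$. Then $q\equiv c\pmod m$, so $c=1$ and $q$ is a power of $\ell^e$. Since $\lambda$ and $\psi\lambda$ are dominant, they are equal, and $\psi=1$. Thus
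\[
G(\F_q)^{\mr{der}}\subset\Delta\subset G(\F_q).
\]
If $G\ne E_8$, the unique Borel subgroup containing $(ab)^2$ reduces to the unique one containing $(\bar a\bar b)^2$, which is defined over $\F_q$. We may therefore assume that it is $B$.

\emph{Descent.} Let $Y_1=\PP^1_K\setminus\{0,1,\infty\}$. Let $\theta_1\colon\pg(Y_1)\to H(\Zb)$ have local monodromies $a$, $b$ and $(ab)^{-1}$ at $0$, $1$ and $\infty$. Conjugation by $g\in\pi_1(Y_1)$ sends each inertia generator to a conjugate of its power by the cyclotomic character. Such powers preserve $\mc C$ and $\mc D$. By the choice of $K$ they preserve the class of $\lambda(\tau)$, which is conjugate to its inverse in $H$ outside types $A_n$ $(n\ge2)$ and $E_6$. By rigidity and density there is a unique $\theta(g)\in H^{\mr{ad}}$ with $\theta_1(g\gamma g^{-1})=\Ad(\theta(g))\theta_1(\gamma)$ for all $\gamma$. Uniqueness shows that $\theta$ is a continuous homomorphism, defined over any finite $E/\Q_\ell$ over which $a$ and $b$ are defined. Since $\Delta$ is $G$-irreducible, the hyperspecial vertex is the only point of the building of $G(E)$ fixed by the geometric monodromy. So $\theta$ fixes this vertex and is integral.

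Put $Y=Y_1$, except in type $D$. There we let $Y$ be the double cover cut out by $H^{\mr{ad}}/G$, which is branched at $1$ and $\infty$. We take the tangential base point above $\infty$ if $G\ne E_8$, and at $0$ if $G=E_8$.

The group $\pg(Y)$ is free on inertia generators at the points above $0$ and $\infty$. Their images under $\theta$ have order dividing $m$, or are unipotent, respectively. They lift uniquely to elements of $\wt G$ with the same property, and this defines $\tilde\theta$. Evaluated on these generators, the two sides of (1) have that property and have the same image in $G$, so (1) holds. For (2), note that $\wt G(\F_q)$ is perfect and that $G(\F_q)$ is the normalizer of $G(\F_q)^{\mr{der}}$.

If $G\ne E_8$, then $\theta(s(\sigma))$ conjugates the regular unipotent element $(ab)^2$ to its $\kappa(\sigma)$-th power. So it lies in $B$ and acts by $\kappa(\sigma)$ on each simple root space, as (3) asserts. If $G=E_8$, then $\bar\theta(s(c))$ inverts the regular semisimple element $\bar a$, so it lies in $\mc D$. So does $\delta(-1)$, and Lang's theorem applies because centralizers of semisimple elements of $E_8$ are connected.

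\emph{Geometric origin.} We first treat $\Ad\theta$. In the classical types it is built from a hypergeometric local system with quasi-unipotent local monodromy, which is of geometric origin (\cite{katz}). In the exceptional types $\wedge^2\mg g=\mg g\oplus\mg g'$, with $\mg g'$ irreducible of dimension greater than $n=\dim\mg g$. We apply Theorem \ref{criterion} to $(\mg g\circ\theta,\mg g'\circ\theta)$, with the conditions
\[
H^0(\mr{Sym}^2\sigma_1)\neq0,\qquad\Hom(\sigma_1,\wedge^2\sigma_1)\neq0,\qquad\Hom(\sigma_2,\wedge^2\sigma_1)\neq0 .
\]
We must check that there are finitely many solutions $(\sigma_1,\sigma_2)$.

Let $\Gamma\subset\mr O_n$ be the algebraic monodromy group of $\sigma_1$. The local monodromy at $1$ is unipotent, so $\Gamma/\Gamma^0$ is cyclic of order dividing both $m$ and $2$. Hence $\Gamma$ is connected. Now $\Lie\Gamma$ is a nonzero submodule of $\mg{so}_n=\sigma_1\oplus\sigma_2$, and $\Gamma\ne\mr{SO}_n$. A proper connected irreducible subgroup of $\mr{SO}_n$, for $n\ge14$, has codimension greater than $n$. So $\Lie\Gamma\cong\sigma_1$.

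The fixed spaces of the three local monodromies of $\Ad\theta$ have dimensions adding up to $n$, by \eqref{dim}, or because $8+120+120=248$. For $\sigma_1$ the sum is at least as large, so $H^1(\PP^1,j_*\sigma_1)=0$. Thus $\sigma_1$ is rigid as a $\Gamma$-local system. There are finitely many choices for $\Gamma$ and for the local conjugacy classes in $\Gamma$, hence finitely many $\sigma_1$. Each determines $\sigma_2$.

So (4) holds for all representations of $G$. It remains to treat a minuscule representation $V$ of $\wt G$. Then $\End V$ is a multiplicity-free representation of $G$. Let $\mc E_j$ be the local systems attached to its constituents. We apply Theorem \ref{criterion} to $V\circ\tilde\theta$, with the conditions $\Hom(\mc E_j,\End\sigma)\ne0$ for all $j$. By counting ranks, they force $\End\sigma\cong\bigoplus\mc E_j$. Since $\det\sigma$ has bounded order, there are finitely many possibilities for $\tr\sigma(\gamma)$ for each loop $\gamma$. Finitely many such traces determine $\sigma$, so there are finitely many solutions.
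\end{proof}

To an irreducible representation $V$ of $\wt G$ we attach a lisse sheaf $\mc V$ on $Y$. If $G=E_8$ it is $V\circ\theta$. Otherwise we let the Borel subgroup of $G$ act on $V$, by dividing the action of its preimage in $\wt G$ by the highest weight. By (1) and (3), $\tilde\theta$ and $\theta\circ s$ together define an action of $\pi_1(Y)=\pg(Y)\rtimes\Gamma_K$ on $V$, and this is $\mc V$.

\begin{lem}\label{stalks}
There is a dense open $Y^\circ\subset Y$ such that $\mc V_y$ is motivic for every $V$ and every point $y$ of $Y^\circ$ over a number field.
\end{lem}
\begin{proof}
It is enough to treat the finitely many fundamental representations. By (4) there is, over a finite extension $K_1$ of $K$, a smooth projective $f\colon X\to Y^\circ$ such that $\mc V$ is geometrically a summand of some $R^if_*\Qb$. The isotypic component is $\mc V\otimes M$, for a nonzero representation $M$ of $\Gamma_{K_1}$. So $\mc V_y\otimes M$ is motivic.

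If $G=E_8$, it follows that $\End\mc V_y$ is motivic. This suffices, because $\End V$ is a faithful representation of $G$. Otherwise, $I$ and $s(\Gamma_K)$ act trivially on the highest weight line of $V$. The injection $\mc V^I\to H^1_c(Y^\circ_{\ov K},\mc V)$ therefore embeds $M$ in $H^1_c(Y^\circ_{\ov K},R^if_*\Qb)$, which is a subquotient of $H^{i+1}_c(X_{\ov K},\Qb)$. So $M$ is motivic, and so is the quotient $\mc V_y$ of $\mc V_y\otimes M\otimes M^\vee$.
\end{proof}

\begin{lem}\label{HT}
Suppose $G\ne E_8$. Let $y$ be a point of $Y$ over a finite extension $E$ of $\Q_\ell$ such that $\theta_y$ is de Rham. Then all Hodge--Tate cocharacters of $\theta_y$ are conjugate to $\delta$.
\end{lem}
\begin{proof}
Let $V$ be a representation of $G$. By Liu--Zhu (\cite{lz}), $V\circ\theta$ is de Rham on $Y_E$, and its labelled Hodge--Tate weights are the same at all points of $Y(E)$. Let $t$ be a coordinate defining the tangential base point. Modulo $\ell^j$, the pull-back of $V\circ\theta$ under a suitable $t=t_1^n$ extends to a locally constant sheaf across $t_1=0$, with stalk $V\circ\theta\circ s$. By Krasner's lemma, nearby $E$-points have the same stalk. So $V\circ\theta\circ s|_{\Gamma_E}$ is a limit of stalks at points of $Y(E)$. The Sen polynomial is continuous in the representation (\cite{sen}), so the Hodge--Tate weights of $V\circ\theta_y$ are the Sen weights of $V\circ\theta\circ s$. By Proposition \ref{families}(3) these are the weights of $V\circ\delta$.
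\end{proof}

\section{Main theorem}

We return to a split connected reductive group $G$ with a principal cocharacter $\delta$, and consider the following condition.
\begin{itemize}
\item[$(*)$] $F$ is totally real, $G$ has no factor of type $A_n$ $(n\ge2)$ or $E_6$, and $\br(c)$ is conjugate to $\delta(-1)$ in $G^{\mr{ad}}$ for every complex conjugation $c$.
\end{itemize}
Odd representations satisfy $(*)$. Indeed, by Cartan's theorem an involution whose fixed space has the dimension of the flag variety is a Chevalley involution. This is inner only if $-1\in W$, and it is then conjugate to $\delta(-1)$. As $\ell$ is odd, $\br(c)$ lies in a torus, and the statement is the same as over $\C$. So the following contains Theorem \ref{intro}.

\begin{thm}\label{main}
Let $\br\colon\Gamma_F\to G(\Fb)$ be continuous and let $F^{\mr{av}}/F$ be finite. There are a finite Galois extension $F'/F$, linearly disjoint from $F^{\mr{av}}$, and a motivic lift $\rho\colon\Gamma_{F'}\to G(\Zb)$ of $\br|_{\Gamma_{F'}}$ such that:
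\begin{enumerate}
\item the Zariski closure of the image of $\rho$ contains $G^{\mr{der}}$;
\item in each simple factor of $G^{\mr{ad}}$ not of type $E_8$, the Hodge--Tate cocharacters of $\rho$ are conjugate to $\delta$;
\item if $(*)$ holds, then $F'$ is totally real.
\end{enumerate}
\end{thm}
\begin{proof}
We may assume $F^{\mr{av}}/F$ is Galois. Let $Z$ be the centre of $G$, and let $G_1,\dots,G_n$ be the simple factors of $G^{\mr{ad}}$. Choose a finite field $k$ such that $G(k)$ contains the image of $\br$. If $(*)$ holds, enlarge $k$ so that each $\br(c)$ is $G(k)$-conjugate to $z\delta(-1)$ for some $z\in Z(k)$; necessarily $z^2=1$. Choose $e$ so that $G(k)$ lies in the product of $Z_0=Z(\F_{\ell^e})$ and the image of $\prod\wt G_i(\F_{\ell^e})$.

Apply Proposition \ref{families} to each $G_i$, with this $e$ and with $d$ the absolute value of the discriminant of $F^{\mr{av}}$. We obtain $K_i,q_i,Y_i,s_i,\theta_i,\tilde\theta_i$. Let $F_1$ be the compositum of $F$ and the $K_i$. It is Galois over $F$, linearly disjoint from $F^{\mr{av}}$, and totally real if $(*)$ holds.

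To account for the centre, let $Y_0$ be the quotient by $Z_0$ of the locus in its regular representation where it acts freely. The Teichm\"uller lift gives $\theta_0\colon\pi_1(Y_0)\to Z_0\subset Z(\Zb)$, with geometric image $Z_0$. Every $z\in Z_0$ with $z^2=1$ is the image of complex conjugation at a real point of $Y_0$: take a general complex vector $v$ with $\bar v=zv$.

Put $Y'=\prod_{i\ge1}Y_i$ and $Y=Y_0\times Y'$, over $F_1$. Then $\pi_1(Y')=\prod\pg(Y_i)\rtimes\Gamma_{F_1}$. Write $G=G'\times G''$, where $G''$ is the product of the factors of type $E_8$. We map $\prod\pg(Y_i)$ to $G(\Zb)$ by the $\tilde\theta_i$. We map $\sigma\in\Gamma_{F_1}$ to the unique lift of $(\theta_i(s_i(\sigma)))_i$ whose $G'$-component lies in $\delta(\kappa(\sigma))U$. By Proposition \ref{families}(1) this defines a homomorphism on $\pi_1(Y')$. Multiplying it by $\theta_0$ gives
\[
\theta\colon\pi_1(Y)\to G(\Zb).
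\]
Let $\Delta=\bar\theta(\pg(Y))$. It contains $Z_0$ and the images of the $\wt G_i(\F_{q_i})$, hence also $G(k)$. By Proposition \ref{families}(2),(3) it is all of $\bar\theta(\pi_1(Y))$.

Let $X\to Y$ be the finite \'etale cover attached to the action $x\mapsto\bar\theta(g)\,x\,\br(g)^{-1}$ of $\pi_1(Y)$ on $\Delta$. It is geometrically connected, and $\bar\theta=\br$ on $\pi_1(X)$. We shrink $X$ so that it lies over the open sets $Y_i^\circ$ of Lemma \ref{stalks}.

Suppose $(*)$ holds, and let $v$ be a real place of $F_1$. Take a real point of $Y'$ close to the tangential base points, in the directions they specify. There the image of complex conjugation is $\Delta$-conjugate to $\delta(-1)$. For $G''$ this is Proposition \ref{families}(3). For $G'$ it follows from the same statement and Sylow's theorem, since $\prod U_i(\F_{q_i})$ has odd order. For a suitable real point of $Y_0$, we get a real point of $Y$ at which complex conjugation is $\Delta$-conjugate to $\br(c_v)$. Hence $X(F_{1,v})\ne\emptyset$.

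The group $\Theta=\theta(\pi_1(X))$ is a compact $\ell$-adic Lie group, so its Frattini subgroup $\Theta'$ is open. Let $Q$ be the image of $\pi_1(X)$ in $\Theta/\Theta'\times\gal(F^{\mr{av}}/F)$. Apply the Chebotarev density theorem to an integral model of $X$, and then Hensel's lemma. For each conjugacy class of $Q$ we obtain a finite place $v$ of $F_1$ and a nonempty open set $\mc U_v\subset X(F_{1,v})$ on which Frobenius maps to that class. We take these places distinct.

Let $S$ consist of these places, their conjugates over $F$, and, if $(*)$ holds, the real places. If the chosen places are large enough, then $X(F_{1,v})\ne\emptyset$ for all $v\in S$. Where $\mc U_v$ has not been defined, let it be $X(F_{1,v})$. Theorem \ref{MB} gives an extension $F'/F_1$ and a point $x\in X(F')$. We replace $F'$ by its Galois closure over $F$, in which $S$ still splits completely. This gives (3).

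Put $\rho=\theta_x$. After conjugation it lifts $\br|_{\Gamma_{F'}}$. The image of $\Gamma_{F'}$ in $Q$ meets every conjugacy class, so it is all of $Q$. Hence $F'$ is linearly disjoint from $F^{\mr{av}}$, and $\rho$ has image $\Theta$. By Proposition \ref{families}(2), this gives (1).

The composite of $\rho$ with an irreducible representation of $G$ is a tensor product of stalks as in Lemma \ref{stalks}, a power of $\kappa$, and a character of finite order. So it is motivic. It is irreducible by (1), and therefore de Rham. Lemma \ref{HT} now gives (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{so}]
Here $\delta=(n-1,\dots,1,0)$. The $(-1)$-eigenspace of an involution in $\mr{SO}_{2n}$ has even dimension, and this dimension determines the conjugacy class. The hypothesis therefore says that each $\br(c)$ is conjugate to $\pm\delta(-1)$, which is $(*)$.
\end{proof}

\appendix

\section{A criterion for geometric origin}\label{origin}

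Let $Y=\A^1\setminus\{s_1,\dots,s_r\}$ over $\ov\Q$, put $S=\{s_1,\dots,s_r,\infty\}$, and identify $\Qb$ with $\C$. A local system on $Y$ is \emph{of geometric origin} if each of its irreducible constituents is, on a dense open subset, a subquotient of $R^if_!\Qb$ for some morphism $f$ of $\ov\Q$-varieties. By resolution of singularities and Deligne's semisimplicity theorem, one can then take $f$ smooth and projective and the constituent to be a direct summand.

\begin{thm}\label{criterion}
Let $\mc V=(\mc V_i)$ be a finite family of irreducible lisse $\Qb$-sheaves on $Y$, of ranks $n_i$, with quasi-unipotent local monodromy. Let $(W_j,\mc E_j)$ be a finite family, where $W_j$ is an algebraic representation of $\prod\mr{GL}_{n_i}$ and $\mc E_j$ is an irreducible local system on $Y$ of geometric origin. Let $\Sigma$ be the set of isomorphism classes of families $\sigma=(\sigma_i)$ of irreducible local systems on $Y(\C)$, of ranks $n_i$, such that:
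\begin{enumerate}
\item[(a)] at each point of $S$, the local monodromy of $\sigma_i$ lies in the closure of the conjugacy class of that of $\mc V_i$;
\item[(b)] $H^0(Y,W_j(\sigma)\otimes\mc E_j)\neq0$ for all $j$.
\end{enumerate}
If $\Sigma$ is finite and contains $\mc V$, then each $\mc V_i$ is of geometric origin.
\end{thm}

The principle, that an isolated Hecke eigenvalue inherits the geometric nature of the Hecke kernels, is that of \cite{kon}, \cite{yun} and \cite{fae}. We detect (b) by poles of $L$-functions. To remove the Eisenstein spectrum we use the device of Lindenstrauss--Venkatesh (\cite{lv}), applied after a convolution.

For $t=(t_0,\dots,t_r)\in\Gm^{r+1}$ with $t_0\ne1$, and $u\in Y$, let $\mc L_{t,u}$ be the rank one local system on $Y\setminus\{u\}$ with monodromy $t_0$ at $u$ and $t_j$ at $s_j$. Let $\sigma$ have rank $n$ and local monodromy $A_j$ at $s_j$. The spaces $H^1_c(Y\setminus\{u\},\sigma\otimes\mc L_{t,u})$ form a local system $\mc H_t(\sigma)$ on $Y$ of rank $rn$, which is additive in $\sigma$ and algebraic in $t$. For $\sigma$ irreducible and $t$ generic it is a middle convolution. It is then irreducible if $r\geq2$, and its local monodromy $B_j$ at $s_j$ is conjugate to $t_0t_jA_j\oplus1$ (\cite[\S3.3]{katz}). By specialization, $B_j$ has the eigenvalues of this matrix for all $\sigma$ and $t$.

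\begin{lem}\label{big}
Let $\sigma$ be irreducible with quasi-unipotent local monodromy, and suppose $r>n+1$. For some $t$ of finite order, the algebraic monodromy group $\Gamma$ of $\mc H_t(\sigma)$ contains $\mr{SL}_{rn}$.
\end{lem}
\begin{proof}
In characteristic $0$ the conclusion is a Zariski-open condition on $t$, so we may take $t$ generic. Let $V$ be the fibre and $V_j=(B_j-1)V$. By irreducibility $V=\bigoplus V_j$. The closure of $\la B_j\ra$ contains a cocharacter $\nu_j$ of weight $1$ on $V_j$ and weight $0$ on $\ker(B_j-1)$.

The group $\Gamma$ is primitive. Indeed, a block of a system of imprimitivity is stable under $\nu_j$. If $B_j$ moves it, it contains no nonzero fixed vector of $B_j$, and so lies in $V_j$. Then no other $B_i$ moves it or its $B_j$-translates, which contradicts irreducibility.

Let $\Gamma_1$ be the normal subgroup generated by $\nu_1$. By primitivity, $\Gamma$ preserves a decomposition $V=V'\otimes V''$, with $\Gamma_1$ irreducible on $V'$ and trivial on $V''$. Since $\dim V''$ divides $n$, we have $\dim V'\ge r>n$. An element acting non-trivially on $\PP(V'')$ has all eigenspaces of codimension at least $\dim V'$. No $B_j$ does so, and hence $\dim V''=1$.

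The cocharacter $\nu_1$ has two weights, so it is non-central in just one simple factor of $\Gamma_1$, and $\Gamma$ permutes the factors transitively. If there were several factors we would get $rn\le n^2$, so there is only one. The two weights have the unequal multiplicities $n$ and $(r-1)n$. By the classification of representations with two weights (\cite{serre}), $\Gamma_1^{\mr{der}}$ is the image of $\mr{SL}_k$ in some $\wedge^j\C^k$. If $2\le j\le k-2$, the multiplicities are $\binom{k-1}{j-1}$ and $\binom{k-1}{j}$, giving $r-1\le k-1\le n$. So $j=1$ or $k-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{criterion}]
We treat $\mc V_1$. Enlarging $S$ does not change $\Sigma$. So we may choose $t^{(i)}$ for each $\mc V_i$ as in Lemma \ref{big}. We may also replace each $\mc E_j$ by its isotypic component in some $R^kf_*\Qb$, with $f$ smooth and projective over $Y$. Let $m$ be a common order for the $t^{(i)}$ and the local eigenvalues of the $\mc V_i$. We spread out $Y$, the $\mc E_j$ and the Kummer sheaves over a ring $R=\mc O_K[1/N]$, for a number field $K\supset\mu_m$. Below, $\F_q$ is a finite field over $R$, of characteristic $p$.

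\emph{Step 1: the automorphic space.} Consider functions on the set of families of vector bundles of ranks $n_i$ on $\PP^1_{\F_q}$, trivialized along $S$. We take each bundle modulo twisting by $\mc O(y_0)$, for a fixed $y_0\in Y(R)$.

For each $i$ and each point of $S$, choose a parabolic subgroup of $\mr{GL}_{n_i}$ and a character of order dividing $m$ of its $\F_q$-points, as follows. An eigenvalue of the local monodromy of $\mc V_i$ with Jordan partition $\nu$ contributes blocks whose sizes form the dual partition, each carrying the corresponding character of the determinant. Let $\varepsilon$ be the projector onto the functions that transform by these characters.

By the spectral decomposition (\cite{mw}) and Theorem \ref{Laf}, each system of Hecke eigenvalues in the $L^2$-spectrum of the image of $\varepsilon$ comes from a family $\sigma$ of tame semisimple Weil sheaves on $Y_{\F_q}$, with local eigenvalues in $\mu_m$. It is cuspidal exactly when all $\sigma_i$ are irreducible. The local components of a cuspidal representation are generic, so they are induced from discrete series. By Mackey's formula, $\varepsilon$ is then nonzero on the representation exactly when $\sigma$ is tame and satisfies (a). (One uses that $\mr{Ind}_{S_\nu}^{S_n}\mr{sgn}$ and $\mr{Ind}_{S_\mu}^{S_n}1$ have a common constituent if and only if $\nu\le\mu^t$.)

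\emph{Step 2: two functions of $\sigma$.} For $u,u'\in Y(\F_q)$, let $\alpha_k$ and $\alpha'_k$ be the Frobenius eigenvalues of $\mc H_{t^{(i)}}(\sigma_i)$ at $u$ and $u'$. Put $M=m\cdot n_i!$ and
\[
P_i(\sigma;u,u')=\prod_{0<|I|=|J|<rn_i}\Bigl(\prod_{k\in I}\alpha_k^M-\prod_{k\in J}\alpha_k'^M\Bigr).
\]
If $\sigma_i$ is geometrically reducible, it has a proper summand $\sigma'$ over the extension of degree $n_i!$. The determinant of $\mc H_{t^{(i)}}(\sigma')$ has geometric order dividing $m$, so $P_i=0$.

Next let $c_{j,k}(\sigma)$ be the coefficient of $T^k$ in $L(Y,W_j(\sigma)\otimes\mc E_j,T)$. Let $b_j$ be the rank of this sheaf, and suppose that the $\sigma_i$ are geometrically irreducible. If (b) fails for $j$, then $H^2_c=0$, and the $L$-function is a polynomial of degree $(r-1)b_j$. Suppose instead that (b) holds for $j$ and that $\sigma$ is pure of weight $0$. Then $H^1_c$ and $H^2_c$ have no weight in common (\cite{weil2}). So the $L$-function is a rational function of degree $(r-1)b_j$ whose denominator has degree between $1$ and $b_j$. Hence $c_{j,k}\neq0$ for some $k$ with
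\begin{equation}\label{range}
(r-1)b_j<k\le rb_j .
\end{equation}

\emph{Step 3: the kernels are geometric.} The functions $P_i$ and $c_{j,k}$ are polynomials, independent of $q$, in sums
\[
\sum_{x\in Y(\F_{q^e})}\tr\bigl(\Fr_x\mid W(\sigma)\otimes\mc E\bigr).
\]
Here $W$ is an algebraic representation, and $\mc E$ is one of the $\mc E_j$ or a Kummer sheaf extended by zero. By the Satake isomorphism they are eigenvalues of Hecke operators. Choose $k_j$ in the range \eqref{range} and $u_i,u_i'\in Y(\F_q)$. Let $D$ be the composite of $\varepsilon$ and the Hecke operator with eigenvalue
\[
\prod_iP_i(\sigma;u_i,u_i')\prod_jc_{j,k_j}(\sigma).
\]
For $y\in Y(\F_q)$, let $T_y$ be the Hecke operator with eigenvalue $\tr(\Fr_y\mid\sigma_1)$.

Cusp forms of our level are supported on finitely many splitting types of bundles, independently of $q$. Let $Z$ be an $R$-scheme of finite type parametrizing the choices of $k_j,u_i,u_i'$ together with two trivialized families of bundles of these splitting types. The kernel of $T_yD$ gives a function on $(Y\times Z)(\F_q)$. We claim that it is a linear combination of the trace functions of finitely many sheaves $\mc K$ on $Y\times Z$ that do not depend on $q$, each a summand of some $R^kf_!\Qb$ defined over $R$.

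Indeed, the Hecke operators at a closed point are polynomials in the minuscule ones, whose kernels count modifications of bundles. A closed point of degree $e$ is an irreducible \'etale divisor of degree $e$, and irreducibility is detected by a linear combination of characters of $S_e$. The traces of powers of Frobenius on $\mc E$ at such a point are polynomials in the traces on exterior powers of the sum of the stalks of $\mc E$ along the divisor. The projector $\varepsilon$ is an average weighted by Kummer characters. So the kernel is a linear combination of sums over the $\F_q$-points of the fibres of fixed $(Y\times Z)$-schemes. The summands are traces on direct summands of sheaves $R^kg_*\Qb$, with $g$ smooth and projective. Such sheaves split off from $Rg_*\Qb$ by Deligne's degeneration theorem, and the claim follows from the trace formula.

After enlarging $N$, we stratify $Z$ by smooth $R$-schemes over which every $\mc K$ is lisse outside a relative \'etale divisor. By Abhyankar's lemma it is tame along this divisor. The restriction of $\mc K$ to the fibre over any point of $Z(\F_q)$ is then the specialization of a local system of geometric origin in characteristic $0$. Its rank and its number of singular points are bounded independently of $q$ and of the point.

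\emph{Step 4: conclusion.} Now fix $p$ so large that it does not divide the orders of the monodromy groups of the $\mc V_i$, which are virtually pro-$\ell$. Then $\mc V$ specializes to a family of tame sheaves on $Y_{\ov\F_p}$. Frobenius preserves (a) and (b), and $\Sigma$ is finite. So $\mc V$ descends to some $\F_q$, with determinants of finite order that are trivial on $\Fr_{y_0}$. By Theorem \ref{Laf} and Step 1, it occurs in the cuspidal part of the image of $\varepsilon$.

The expression defining $P_i$ does not vanish identically on $\mr{SL}_{rn_i}\times\mr{SL}_{rn_i}$. By Lemma \ref{big} and Chebotarev's theorem, after replacing $q$ by a suitable and arbitrarily large power there are $u_i,u_i'$ with $P_i(\mc V;u_i,u_i')\ne0$. By Step 2 we can choose the $k_j$ so that $c_{j,k_j}(\mc V)\neq0$.

With these choices $D$ does not kill $\mc V$. By Step 2 it kills the whole spectrum except for the cuspidal $\sigma$ that lie geometrically in $\Sigma$. Hence
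\[
T_yD=\sum_{\mc U}\tr(\Fr_y\mid\mc U)\,D_{\mc U}.
\]
Here $\mc U$ runs over at most $|\Sigma|$ geometrically distinct, geometrically irreducible sheaves, including $\mc V_1$. The operators $D_{\mc U}$ are independent of $y$, their kernels are sums of products of cusp forms, and $D_{\mc V_1}\ne0$.

Evaluate at a point of $Z(\F_q)$ where the kernel of $D_{\mc V_1}$ is nonzero. We get a linear relation on $Y(\F_q)$ between the trace functions of the $\mc U$ and those of the $\mc K$, in which $\mc V_1$ has nonzero coefficient. Discard the singular points and decompose the $\mc K$ into irreducible constituents. A constituent that is not geometrically irreducible has trace $0$ at rational points. The others we normalize to have weight $0$.

By \cite{weil2}, the trace functions of geometrically distinct such sheaves have Gram matrix $q\cdot\mr{Id}+O(\sqrt q)$. The size of the matrix and the implied constant are bounded by Step 3, so for large $q$ these functions are linearly independent. Therefore $\mc V_1$ is geometrically a constituent of the restriction of some $\mc K$. By the end of Step 3, it is of geometric origin.
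\end{proof}

\end{document}
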